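\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem*{definition}{Definition}
\newtheorem*{known}{Dranishnikov's Theorems}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\e}{\epsilon}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\St}{St}

\title{On stabilization of uniformly contractible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hyperspherical manifold, asymptotic dimension, coarse embedding}

\begin{document}

\begin{abstract}
We prove that $X\times\R$ is integrally hyperspherical for every uniformly
contractible manifold $X$ of finite asymptotic dimension, and we show by an
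example that the factor $\R$ cannot be dropped. We also construct a uniformly
contractible manifold $X$ which embeds coarsely into a Hilbert space, although
$X\times\R^m$ is not hyperspherical for any $m$. Bounded geometry is neither
assumed in the theorem nor claimed for the examples.
\end{abstract}

\maketitle

\section{Introduction}

All Riemannian manifolds in this paper are complete and of positive dimension.
Such a manifold is \emph{uniformly contractible} if for every $r$ there is $S$
such that each ball of radius $r$ is null-homotopic in the concentric ball of
radius $S$. The basic examples are the universal covers of closed aspherical
manifolds. The study of their scalar curvature led to the following way of
saying that a manifold is large.

\begin{definition}[\cite{GL}]
An oriented $n$-manifold $X$ is hyperspherical if for every $\e>0$ there is an
$\e$-Lipschitz map of nonzero degree from $X$ to the unit sphere $S^n$ which is
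constant outside a compact set. It is integrally hyperspherical if the degree
can always be taken equal to one.
\end{definition}

\begin{problem}[Gromov \cite{G1}]
Does uniform contractibility imply hypersphericity?
\end{problem}

The integral version fails by an example of Dranishnikov, Ferry and Weinberger
\cite{DFW}, which rests on a torsion phenomenon in infinite dimensions. See
\cite{Dr5} for a recent survey of notions of largeness.

The general positive results involve a Euclidean factor. Recall that
$\asdim X\le N$ if for every $r$ there is a uniformly bounded open cover of $X$,
of multiplicity at most $N+1$, such that each set of diameter $\le r$ lies in a
member. A map is a \emph{coarse embedding} if the distances between images are
bounded above and below by functions of the distances in the source which tend
to infinity.

\begin{known}[\cite{Dr1}]
Let $X$ be a uniformly contractible manifold.

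{\rm(A)} If $\asdim X<\infty$, then $X\times\R^m$ is integrally hyperspherical
for some $m$.

{\rm(B)} If $X$ has bounded geometry and embeds coarsely into a Hilbert space,
then for every $\e>0$ there are $m=m(\e)$ and an $\e$-Lipschitz map of degree
one from $X\times\R^m$ to the unit sphere.
\end{known}

In (A) the number $m$ is the dimension of a non-positively curved manifold
containing $X$, about $2\asdim X+2$. No factor is needed when
$\asdim X=\dim X$ \cite[Theorem 8.8]{Dr2}. For universal covers the conclusion
of (A) was strengthened to hypereuclidean in \cite{Dr3}, again after
multiplication by a Euclidean space of large dimension. We find the best value
of $m$ in (A).

\begin{theorem}
If $X$ is a uniformly contractible manifold of finite asymptotic dimension,
then $X\times\R$ is integrally hyperspherical.
\end{theorem}

\begin{theorem}
For every $n\ge5$ there is a uniformly contractible Riemannian metric on $\R^n$
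which has finite asymptotic dimension and is not hyperspherical.
\end{theorem}

The question whether the Euclidean factor can be avoided for manifolds lying
in a Hilbert space is raised in \cite{Dr1}. We show that coarse embeddability
does not even allow one to keep this factor fixed.

\begin{theorem}
For every $n\ge4$ there is a uniformly contractible manifold $X$, diffeomorphic
to $\R^n$, which embeds coarsely into a Hilbert space and such that
$X\times\R^m$ is not hyperspherical for any $m\ge0$.
\end{theorem}

Theorems 2 and 3 exclude all nonzero degrees, not only degree one. Neither
construction gives bounded geometry. Thus (A) is now sharp, but we have not
been able to settle the following part of the question about (B).

\begin{problem}
Can the manifold in Theorem 3 have bounded geometry?
\end{problem}

Theorem 1 is proved in Section 2. We stretch the Euclidean factor, as in
\cite{Dr1}, and use Manin's shadowing principle \cite{Ma} in place of an
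ambient manifold. Section 3 contains two lemmas common to both examples. Their
general scheme comes from the Edwards--Walsh construction \cite{W}, from
\cite{DFW}, and from the approximation theorem of Ferry and Okun \cite{FO}.
The obstruction in Theorem 2 (Section 4) is a fundamental cycle of finite mass,
obtained from Gromov's vanishing theorem for bounded cohomology. The effect of
a factor $\R$ on bounded cochains was used earlier, for asymptotic dimension,
in \cite{Dr4}. The obstruction in Theorem 3 (Section 5) is concentration of
measure, in the spirit of \cite{GM}, and the embedding uses the walls in mod 2
homology covers from \cite{AGS}. The recent counterexample to the coarse
Novikov conjecture \cite{O} is a union of graphs and is not used here.

\section{Proof of Theorem 1}

Simplicial complexes carry the $l_1$-metric on barycentric coordinates.

\begin{lemma}[Manin]
For all $N$ and $d\ge2$ there is $C=C(N,d)$ with the following property. Let
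$(K,L)$ be a finite simplicial pair with $\dim K\le N$. Let $f:K\to S^d$ be
smooth on each simplex and constant on $L$, with $\|f^*\vol\|_\infty\le1$.
Then $f$ is homotopic rel $L$ to a map which is $C$-Lipschitz on each simplex.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.1]{Ma}, if $Y$ is a compact simply connected manifold with
minimal model $m_Y$, and both the Lipschitz constant of $f|_L$ and the
dilatation of $f^*m_Y$ are at most $\lambda$, then $f$ is homotopic rel $L$ to
a $C(\lambda+1)$-Lipschitz map. Here $C$ depends on $K$ only through its
dimension. The generators of the minimal model of $S^d$ can be sent to $\vol$
and, for even $d$, to $0$. So the dilatation is bounded in our case.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $\dim X=n$, $\asdim X=N$ and $\e>0$. Take a locally finite uniformly
bounded cover of multiplicity $\le N+1$ with a large Lebesgue number. The
projection to its nerve is a proper $\e$-Lipschitz map $p:X\to K$, with
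$\dim K\le N$. Uniform contractibility and the usual induction on skeleta give
a proper map $r:K\to X$ such that $rp$ is properly homotopic to the identity.
Compose $r$ with a degree one map $X\to S^n$ supported in a disc, and
approximate. We get a map $g:K\to S^n$, smooth on each simplex and equal to
the base point $*$ outside a finite subcomplex, with $\deg gp=1$.

Fix a smooth map $h:S^n\times\R\to S^{n+1}$ of degree one which is constant on
$\{*\}\times\R$ and outside $S^n\times[0,1]$. Put $f(y,t)=h(g(y),t/T)$. Since
$h^*\vol$ is a form of top degree, $f^*\vol$ is a uniformly bounded function
times $T^{-1}g^*\vol\wedge dt$. Triangulate $K\times\R$ by the standard
subdivision of the prisms $\sigma\times[j,j+1]$. For large $T$ we have
$\|f^*\vol\|_\infty\le1$. By Lemma 1, a compactly supported homotopy takes $f$
to a map $f'$ which is $C(N+1,n+1)$-Lipschitz on each simplex.

Two points $y,y'\in K$ with $|y-y'|<1$ are joined, through the normalization of
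the coordinatewise minimum of $y$ and $y'$, by two segments lying in simplices,
of total length $\le2|y-y'|$. Hence $f'$ is $C'$-Lipschitz on $K\times\R$, where
$C'$ depends only on $N$ and $n$. The map $(x,t)\mapsto f'(p(x),\e t)$ has
degree one and is $C'\e$-Lipschitz.
\end{proof}

\section{Metrics defined by covers}

A \emph{chain} of sets is a finite sequence in which consecutive sets
intersect. For a cover $\sW$ let $d_\sW(x,y)$ be the least number of members
of $\sW$ in a chain from $x$ to $y$.

\begin{lemma}
Let $\sW$ be a cover of $\R^n$, $n\ge3$, by connected open sets, such that
$d_\sW$-bounded sets are relatively compact. Then there is a complete
Riemannian metric $g$ on $\R^n$ for which the identity
$(\R^n,d_g)\to(\R^n,d_\sW)$ is a quasi-isometry.
\end{lemma}

\begin{proof}
Take a complete metric $g_0$ so large that every closed unit ball lies in a
member of $\sW$, and take a maximal $1$-separated set. For any two points $x,y$
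of this set with $d_\sW(x,y)\le3$, possibly equal, choose a smooth circle
$\alpha$ of $d_\sW$-diameter $\le3$ passing within distance $1$ of $x$ and
of $y$. These circles form a locally finite family. Since $n\ge3$, we may take
them embedded, with disjoint tubular neighborhoods $N_\alpha$ of radii $<1$.

The points outside the open tubes at distance $\le3$ from $\alpha$ form a
compact set. By general position and compactness, they can all be joined to
$\partial N_\alpha$ by paths of length $\le4$ lying in a compact set $Q_\alpha$
which misses all the circles. The family $\{Q_\alpha\}$ can be taken locally
finite. Let $\chi:\R^n\to[0,1]$ be a smooth function with support in the open
tubes and disjoint from all $Q_\alpha$. We take it to be a nonincreasing
function of the radius in each tube, equal to $1$ near the circle. Put
\[
g=\mu^2g_0+d\chi^2 ,
\]
where $0<\mu\le1$ is smooth, $\mu=1$ where $\chi<1$, and $\mu$ is so small on
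the circles that each has $g$-length $\le1$.

A path of $g$-length $<1$ either stays in one tube or has $g_0$-length $<1$.
Hence $d_\sW\le5(d_g+1)$, and $g$ is complete. Conversely, radial segments in
the tubes have $g$-length $\le2$. So a point at $g_0$-distance $\le2$ from
$\alpha$ is at $g$-distance $\le8$ from it. Two points of a member of $\sW$ are
at $g_0$-distance $\le2$ from a common circle. Hence $d_g\le17d_\sW$.
\end{proof}

Uniform contractibility and finiteness of $\asdim$ pass from $d_\sW$ to $d_g$.

Below, \emph{simply connected} includes nonempty and connected. Closeness of
maps into $\R^n$ is measured by a positive continuous function, so that
locally finitely many open conditions can be met at once.

\begin{lemma}
Let $L$ be a closed subpolyhedron of codimension $\ge2$ in a PL manifold $M$.
Let $P=M\times\{0\}\cup L\times[0,1]$, and let $r:P\to M=M\times\{0\}$ be the
projection. Then there is a proper surjection $\phi:M\to P$ such that
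\begin{enumerate}
\item $r\phi$ is as close to the identity as we wish, and $\phi$ is properly
homotopic to the inclusion;
\item preimages of connected sets are connected;
\item if the codimension is $\ge3$, preimages of simply connected open sets and
of simply connected compact subpolyhedra are simply connected and triangulable.
\end{enumerate}
\end{lemma}

\begin{proof}
Triangulate $M$ finely with $L$ as a full subcomplex, and let $L^c$ consist of
the simplices disjoint from $L$. Write the points of $M$ in join coordinates as
$(1-s)y+sx$, with $y\in L^c$ and $x\in L$. Let $\phi$ send this point to
$(1-2s)y+2sx\in M$ if $s\le\frac12$, and to $(x,2s-1)$ if $s\ge\frac12$. Then
$r\phi$ preserves simplices, which gives (1).

A fiber of $\phi$ is either a point or a copy of
$\operatorname{lk}(\sigma)\cap L^c$ for a simplex $\sigma$ of $L$. The latter is
a deformation retract of $\operatorname{lk}(\sigma)\setminus L$. This is the
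complement of a subpolyhedron of codimension $\ge2$ in a sphere of dimension
$\ge1$, so it is connected. In case (3) the codimension is $\ge3$ and the sphere
has dimension $\ge2$, so it is simply connected. Now (2) holds because $\phi$
is closed. Preimages of compact polyhedra are semialgebraic, and (3) follows
from Smale's Vietoris theorem \cite{S}.
\end{proof}

\section{Proof of Theorem 2}

We use real singular chains $z=\sum a_\zeta\zeta$, possibly infinite, with the
\emph{mass} $|z|=\sum|a_\zeta|$.

\begin{lemma}
For every $q\ge0$ there is $c_q$ such that, in every simply connected countable
polyhedron, each reduced $q$-cycle $z$ of finite mass bounds a chain of mass
$\le c_q|z|$.
\end{lemma}

\begin{proof}
The bounded cohomology of such a space vanishes in positive degrees
\cite{G2,I}. Hence so does its $l_1$-homology \cite{MM}. Degree zero is
obvious. The open mapping theorem gives a constant for each space. If these
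constants were unbounded along a sequence of spaces, there would be no
constant for their wedge, which retracts onto each of them.
\end{proof}

Thus the method of acyclic carriers applies. Suppose that simply connected
polyhedra $Y_\sigma$ are assigned monotonically to the simplices of a complex.
Then there is an augmentation preserving chain map carried by them, and the
mass of the image of $\sigma$ is bounded in terms of $\dim\sigma$. Any two such
chain maps with values of finite mass are joined by a carried chain homotopy,
whose masses are bounded in terms of theirs.

Call a cover $\sS$ of $\R^n$ by connected open sets \emph{admissible} if $|x|$
varies by at most $4$ on each set of $d_\sS$-diameter $\le2$. A chain is
\emph{$\sS$-small} if each of its simplices lies in a member of $\sS$. A
\emph{fundamental cycle} is a locally finite cycle representing $[\R^n]$. Put
\[
\|z\|=\sum|a_\zeta|\,2^{\min\{|x|\,:\,x\in\operatorname{im}\zeta\}} .
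\]

\begin{lemma}
For $n\ge5$ there is $C=C(n)\ge1$ with the following property. Let $\sS$ be an
admissible cover and $E$ an $\sS$-small fundamental cycle with
$\|E\|<\infty$. Then there are an admissible cover $\sS'$, an $\sS'$-small
fundamental cycle $E'$, an open cover $\sU$ of multiplicity $\le2n+3$ and a
chain $W$ such that, with $d=d_\sS$ and $d'=d_{\sS'}$:
\begin{enumerate}
\item every set of $d'$-diameter $\le4$ lies in a member of $\sU$, and every
member of $\sU$ is null-homotopic in a set of $d$-diameter $\le2$;
\item $d'\le Cd$;
\item $E'-E=\partial W$, the simplices of $W$ have $d$-diameter $\le2$, and
$\|E'\|+\|W\|\le C\|E\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $n$.

\emph{Construction.} Take a triangulation of $\R^n$ such that the closed star
of each vertex lies in a convex open subset of a member of $\sS$. Let $T$ be
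its fundamental cycle. Then $T-E=\partial Q$ for a locally finite $\sS$-small
chain $Q$. Call the vertices of the simplices of $T,E,Q$ \emph{nodes}. Join any
two nodes at $d$-distance $\le3$ by a path made of three $\sS$-small singular
edges. Glue all these singular simplices along their common faces. We obtain a
locally finite complex of dimension $\le n+1$ with a tautological proper map
$\psi$ to $\R^n$. It contains a copy of $\R^n$, formed by $T$. Attach to this
copy a collar $\R^n\times[0,1]$, triangulated by prisms, and extend $\psi$ by
the projection. Denote the free end of the collar by $M$ and identify it with
$\R^n$.

Let $K$ be the second barycentric subdivision of the resulting complex. It is
a simplicial complex, which we regard as a subset of $l_1(K^{(0)})$. Put
$\rho=1/(8n+12)$. A bounded positive number of further barycentric
subdivisions gives a triangulation $\hat K$ of $K$ of mesh $<\rho$ in this
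metric. Let $L$ be the $2$-skeleton of $\hat K$. Since $n\ge5$, there is a
proper PL embedding $\iota:L\to M$ which is close to $\psi$ and is the identity
on $L\cap M$. Apply Lemma 3 to $\iota(L)$, and write
$P=M\cup_\iota(L\times[0,1])$. Define $\Psi:P\to l_1(K^{(0)})$ to be the
inclusion on $M$, and
\[
\Psi(x,t)=tx+(1-t)\iota(x)\quad\text{on }L\times[0,1].
\]
Then $p=\Psi\phi$ is a partition of unity on $\R^n$ of multiplicity $\le2n+3$.
Let $\sU$ consist of the sets $U_v=\{p_v>0\}$, $v\in K^{(0)}$. Let $\sS'$
consist of all connected open sets $S$ with $\diam p(S)<\rho$.

\emph{Property} (1). Some coordinate of $p(x)$ is at least $4\rho$. This gives
the first assertion. Let $\St v$ be the closed star of $v$ in $K$. The compact
set $\psi(\St v)$ lies in the union $O_v$ of the members of $\sS$ containing
$\psi(v)$, and $O_v$ has $d$-diameter $\le2$. If $v\notin M$, then
$\phi(U_v)\subset(L\cap\St v)\times(0,1]$. So the inclusion of $U_v$ is close
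to a map which factors through $\psi|_{\St v}$, and hence is null-homotopic
in $O_v$. If $v\in M$, then $U_v$ lies in a small neighborhood of
$\psi(\St v)$. Because of the collar, this neighborhood lies in a convex subset
of a member of $\sS$. This proves (1), and it follows that $\sS'$ is
admissible.

\emph{Property} (2). If $\phi(x)$ and $\phi(y)$ are joined in $P$ by a path
whose image under $\Psi$ has length $\ell$, then $d'(x,y)\le\ell/\rho+1$ by
Lemma 3(2). Measure paths in this way. From $\phi(x)$ we reach $L\times\{1\}$
by a path of bounded length: if $\phi(x)\in M$ we first move to a vertex of
its simplex in $\hat K$, and then we go up the cylinder. Every original cell
contains a bounded number of simplices of $\hat K$. So a further path of
bounded length in $L\times\{1\}$ leads to a node at bounded $d$-distance
from $x$. Two nodes at bounded $d$-distance are joined, through vertices
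of $T$, by a bounded number of the added paths. Hence the members of $\sS$
have bounded $d'$-diameter.

\emph{Property} (3). For a simplex $\sigma$ of $\hat K$, the set $\sigma\cap M$
is a face of $\sigma$ or is empty. Put
\[
C_\sigma=(\sigma^{(2)}\times\{1\})\cup((\sigma\cap M)^{(2)}\times[0,1])
\cup(\sigma\cap M)\subset P,\qquad Y_\sigma=\phi^{-1}(C_\sigma).
\]
The set $C_\sigma$ is simply connected, and hence so is $Y_\sigma$. Also
$p(Y_\sigma)\subset\sigma$, so $Y_\sigma$ lies in a member of $\sS'$. Let
$\Theta$ be a chain map of bounded mass carried by the $Y_\sigma$. Let $\hat T$
be the fundamental cycle of $M$ in $\hat K$, and let $\hat E$ be the
subdivision of $E$, regarded as a cycle in $\hat K$. Since $Y_\sigma$ is close
to $\psi(\sigma)$, the ratio $\|\Theta\hat E\|/\|E\|$ is bounded.

Write $z\sim z'$ if $z-z'$ bounds an $\sS'$-small chain whose mass over every
compact set is finite. The cycles $\hat T$ and $\hat E$ are homologous in
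$\hat K$, so $\Theta\hat E\sim\Theta\hat T$. Take a fine triangulation $\tau$
of $P$ in which all $C_\sigma$, and all simplices of $\hat K$ in $M$, are
subcomplexes. Let $T_\tau$ be the fundamental cycle of $M$ in $\tau$. Let
$\Theta_\tau$ be a chain map on $\tau$ carried by the preimages of the closed
simplices. Comparison in the carriers $Y_\sigma$, $\sigma\subset M$, gives
$\Theta\hat T\sim\Theta_\tau T_\tau$.

Let $h$ be a simplicial approximation of $\phi$ from a fine triangulation of
$\R^n$, with fundamental cycle $T'$, to $\tau$. Then $h_\#T'=T_\tau$, by
Lemma 3(1) and because $\dim(L\times[0,1])<n$. For a simplex $\beta$ of $T'$,
the union of the open stars of the vertices of $h(\beta)$ is contractible. Its
preimage under $\phi$ belongs to $\sS'$, and it carries both $\beta$ and
$\Theta_\tau h_\#\beta$. Hence $T'\sim\Theta_\tau T_\tau$.

Thus $T'-\Theta\hat E=\partial Q'$ for an $\sS'$-small chain $Q'$ of locally
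finite mass. Write $Q'=Q_1+Q_2$, where $Q_1$ is a locally finite part of $Q'$
and $\|Q_2\|\le\|E\|$. Then
\[
E'=T'-\partial Q_1=\Theta\hat E+\partial Q_2
\]
is an $\sS'$-small fundamental cycle, and $\|E'\|/\|E\|$ is bounded.

It remains to join $\Theta\hat E$ to $E$. On $\bigcup Y_\sigma$ the map $\psi p$
is close to the identity, so a linear homotopy joins $\Theta\hat E$ to
$\psi_\#p_\#\Theta\hat E$. The chain map $p_\#\Theta$ is carried by the
simplices of $\hat K$, which joins this cycle to $\psi_\#\hat E$. The last
cycle is an iterated barycentric subdivision of $E$. All three chain homotopies
are $\sS$-small and have bounded mass on each simplex. Together with $Q_2$
they form $W$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $\sS_0$ consist of the sets $\{j-\frac13<|x|<j+\frac43\}$, $j\ge0$. Let
$z_0$ represent $[S^{n-1}]$, let $q$ be a self-map of $S^{n-1}$ of degree $4$,
and put $z_j=4^{-j}q^j_\#z_0$. If $\partial y_0=z_1-z_0$, then
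$y_j=4^{-j}q_\#^jy_0$ has boundary $z_{j+1}-z_j$. In polar coordinates, take
the prisms $z_j\times[j,j+1]$ and the chains $\pm y_j\times\{j+1\}$ for
$j\ge1$, and a filling of $z_1$ in the unit ball. They add up to an
$\sS_0$-small fundamental cycle $E_0$ with $\|E_0\|<\infty$.

Iteration of Lemma 5 gives $\sS_i,\sU_i,E_i,W_i$, where $\sU_i$ is produced
together with $\sS_i$, and
\[
E_{i+1}-E_i=\partial W_i,\qquad\|W_i\|\le C^{i+1}\|E_0\|.
\]
Put $d_i=d_{\sS_i}$. By property (1),
\begin{equation}
d_{i+1}(x,y)\le2^{k+1}\ \Longrightarrow\ d_i(x,y)\le2^k\qquad(k\ge1).\tag{$*$}
\end{equation}
In particular, members of $\sS_j$ have $d_i$-diameter $\le2$ for $i\le j$. Let
$B_i$ be the Euclidean ball of radius $a_i=10(i+1)^2$ about $0$. Let $\sW$
consist, for all $i$, of the members of $\sS_i$ which meet $B_i$. Let $X$ be
$\R^n$ with the metric given by Lemma 2.

\emph{Contractibility and dimension.} Fix $k\ge1$, and let $J$ be large in terms
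of $k$. Suppose that a set $Z$ of $d_\sW$-diameter $\le2^k$ meets
$B_J\setminus B_{J-1}$. The shortest chains joining its points miss $B_{J-2}$,
so they consist of members of $\sS_j$ with $j\ge J-1$. Thus $Z$ has
$d_{J-1}$-diameter $\le2^{k+1}$. By $(*)$ it has $d_{J-k}$-diameter $\le4$, and
hence lies in a member of $\sU_{J-k}$.

A member of $\sU_{J-k}$ meeting $B_J\setminus B_{J-1}$ is null-homotopic in a
set of $d_{J+1}$-diameter $\le2C^{k+2}$, by (1) and (2). The corresponding
chains stay in $B_{J+1}$, so the same bound holds for $d_\sW$. The remaining
sets $Z$ lie in a single Euclidean ball. Hence $X$ is uniformly contractible.
This ball and the members just selected, for all large $J$, form a uniformly
bounded cover in which every such $Z$ lies in a member. At most two values of
$J$ contribute at a given point, so the multiplicity is $\le4n+7$. Hence
$\asdim X<\infty$.

\emph{Degree.} Let $f:X\to S^n$ be $\e$-Lipschitz and constant outside
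$B_{J-1}$. Call a singular simplex \emph{short} if it has $d_\sW$-diameter
$\le4$ or misses $B_{J-1}$. For small $\e$, let $c(\zeta)$ be the oriented
volume of the geodesic simplex spanned by the images of the vertices of a short
$n$-simplex $\zeta$, divided by the volume of $S^n$. Then $c$ is a cocycle on
short simplices, $c(E_J)=\deg f$, and $|c|\le C_1\e^n$ with $C_1$ independent
of $f$ and $J$.

Write $W_i=W_i^{in}+W_i^{out}$, where $W_i^{in}$ consists of the simplices
meeting $\{|x|\le a_i-4\}$. These are short. Consider
\[
E^*=E_J-\sum_{i<J}\partial W_i^{in}=E_0+\sum_{i<J}\partial W_i^{out}.
\]
By the first expression, $E^*$ consists of short simplices and
$c(E^*)=\deg f$. By the second,
\[
|E^*|\le\|E_0\|\Big(1+(n+2)\sum_{i\ge0}C^{i+1}2^{4-a_i}\Big)=C_2<\infty .
\]
So $|\deg f|\le C_1C_2\e^n$, and $\deg f=0$ for small $\e$.
\end{proof}

\section{Proof of Theorem 3}

Let $M=S^k$, where $k=n-1\ge3$. In this section a \emph{cover} of $M$ is a
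finite indexed cover by nonempty connected open sets. We regard it also as a
graph, in which intersecting members are adjacent, with the path metric $d$.
In any graph, $z\approx z'$ means that $z$ and $z'$ are equal or adjacent.

Let $\e<1$. An \emph{$(\ell,\e)$-family} on a cover $\sU$ consists of continuous
maps $f_U:\R^\ell\to S^{k+\ell}$, $U\in\sU$, equal to the base point outside a
compact set, such that $|f_U(b)-f_{U'}(b)|\le\e$ whenever $U\approx U'$. Let
$p=(p_U)$ be a partition of unity subordinate to $\sU$. The vector
$\sum p_U(y)f_U(b)$ is never zero, and its normalization is a map
$M\times\R^\ell\to S^{k+\ell}$. The degree of this map does not depend on $p$.
We call it the \emph{degree} of the family.

\begin{lemma}
For every cover $\sU$ of $M$, integer $R\ge1$ and $0<\delta\le1/100$ there are
a cover $\sU'$ and a map $\pi:\sU'\to\sU$, with $T\subset\pi(T)$ for all $T$,
such that:
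\begin{enumerate}
\item for $T\in\sU'$ and $\rho\le R$, the union of the members of $\sU'$ within
distance $\rho$ of $T$ is null-homotopic in the union of the members of $\sU$
within distance $\rho+1$ of $\pi(T)$;
\item there is a $3$-Lipschitz map $\Phi$ from $\sU'$ to an $L_1$-space with
$\|\Phi(T)-\Phi(T')\|\ge d(\pi T,\pi T')-2$;
\item if $1\le\ell\le R$ and $\e\le1/10$, then for every $(\ell,\e)$-family on
$\sU'$ there is an $(\ell,\e+3\delta)$-family of the same degree on $\sU$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The graph $G$.} Put $D=\diam\sU+1$, and fix a partition of unity $p$ and an
order on $\sU$. For $y\in M$ divide $[0,1)$ into consecutive half-open
intervals of lengths $p_U(y)$. Let $\sigma_\omega(y)$ be the member whose
interval contains $\omega$. It contains $y$. Choose $\eta>0$ so small that
\begin{itemize}
\item every closed ball of radius $(2R+1)\eta$ is convex and lies in a member
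of $\sU$;
\item for $y,y'$ at distance $\le2\eta$, the set of $\omega$ with
$\sigma_\omega(y)\ne\sigma_\omega(y')$ has measure $\le1/(2D)$.
\end{itemize}
Let $\sV$ be a finite set of closed $\eta$-balls $V$, with centers $x_V$, whose
interiors cover $M$. Choose $\sigma(V)\in\sU$ containing the ball of radius
$(2R+1)\eta$ about $x_V$, and put $\sigma(U)=U$ for $U\in\sU$.

Let $Z$ be the graph with vertex set $\sU\sqcup\sV$ and the following edges.
\emph{Inner} edges join intersecting members of $\sV$. \emph{Outer} edges are
the edges of $\sU$ and the edges from $V$ to $\sigma(V)$. Orient the outer
edges, and let $F$ be the free group on them. For $z\approx z'$ define
$\lambda(z,z')\in F$ to be the corresponding generator or its inverse on an
outer edge, and $1$ otherwise. By residual finiteness, $F$ has a finite
quotient $A$ in which no nontrivial element of length $\le2R+1$ dies. We can
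also assume that the mod 2 abelianization of $F$ factors through $A$. So each
$a\in A$ determines a mod 2 chain $\chi(a)$ of outer edges.

Let $H>2R+1$ and then $N$ be large integers. They are specified in the proofs
of (2) and (3) respectively. The vertices of $G$ are the pairs $(z,u)$, where
$z$ is a vertex of $Z$ and $u\in A^N$. We declare $(z,u)\approx(z',u')$ if
$z\approx z'$ and
\[
u_i\lambda(z,z')=u_i'\quad\text{for all but at most $N/H$ indices }i.
\]
For $g=(z,u)$ put $\sigma(g)=\sigma(z)$.

\emph{Balls in $G$.} Let $Y$ be the union of $M$ and the outer edges, the vertex
$V$ being attached at $x_V$. Let $Y_z$ be the union of the closed halves of the
outer edges at $z$, together with the ball $V$ if $z=V$. Since members of $\sU$
are connected, there is a retraction $\psi:Y\to M$ with
$\psi(Y_z)\subset\sigma(z)$. Let $q:G\to Y$ be the projection to $Z$ followed by
the map which sends inner edges to shortest geodesics.

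Since $k\ge3$, there is a PL embedding $\iota:G\to M$ close to $\psi q$, with
$\iota(V,1)=x_V$. Form $P=M\cup_\iota(G\times[0,1])$ and $r:P\to M$ as in
Lemma 3. For a vertex $g$ let $C_g\subset G\times\{1\}$ be the union of the
closed half-edges at $g$. If $g=(V,1)$, add to $C_g$ the segment
$\{g\}\times[0,1]$ and the ball $V\subset M$. The sets $C_g$ are compact and
connected, and $C_g\cap C_{g'}\ne\emptyset$ exactly when $g\approx g'$. Extend
$q$ to $\bigcup C_g$ by the identity on $M$ and by constants on the segments.
Then $q(C_{(z,u)})\subset Y_z$, and $\psi q$ is close to $r$.

Let $B$ be the ball of radius $\rho\le R$ about a vertex $g_0$ of $G$. Put
$C_B=\bigcup_{g\in B}C_g$ and $O_B=\bigcup_{g\in B}\sigma(g)$. We claim that
$\psi q|_{C_B}$ is null-homotopic in $O_B$.

Along a closed path of length $\le2R+1<H$ in $G$, some index $i$ is never
exceptional. So the product of the labels $\lambda$ is trivial in $A$, and hence
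in $F$. It follows that $q|_{C_B}$ lifts to the $F$-covering $\tilde Y$ of $Y$
defined by the labels. Collapsing the copies of $M$ in $\tilde Y$ gives a
forest. Hence a path which leaves a copy of $M$ can return only by the same
edge. So all vertices of $B$ which lift to a given copy are joined there, by at
most $\rho$ inner edges, to one vertex $V_0$. This is the point of entry, or
the lift of $g_0$. In each such copy add to the lifted image the ball of radius
$(2R+1)\eta$ about $x_{V_0}$. The result is a tree of convex balls and segments.
It is contractible, and it maps into $O_B$. This proves the claim.

\emph{The cover.} There are finitely many balls $B$, and the $O_B$ are open. So,
for $\iota$ close enough to $\psi q$, the sets $C_g$ have open neighborhoods
$N_g$ in $P$ with the following properties. They intersect only when
$g\approx g'$, we have $r(\overline{N_g})\subset\sigma(g)$, and $r$ restricted
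to $\bigcup_{g\in B}N_g$ is null-homotopic in $O_B$ for all $B$. Take
$\phi:M\to P$ from Lemma 3, with $r\phi$ within $\eta/4$ of the identity. We
take it so close that on $\phi^{-1}(N_g)$ the geodesic homotopy from the
identity to $r\phi$ stays in $\sigma(g)$. Then
$\bigcup_{g\in B}\phi^{-1}(N_g)$ is null-homotopic in $O_B$.

Choose connected open sets $W_g\supset C_g$ with $\overline{W_g}\subset N_g$. Add
to them finitely many \emph{tiny} connected open sets covering $P$, so small
that
\begin{itemize}
\item a chain of at most $H$ tiny sets which meets $W_g$ lies in $N_g$;
\item the preimage under $\phi$ of a chain of at most $2R+1$ tiny sets has
diameter $\le\eta$.
\end{itemize}
Let $\sU'$ consist of the preimages under $\phi$ of all these sets. As a graph
it contains $G$. If $T\in\sU'$ is within distance $H$ of $G$, let $g(T)$ be a
nearest vertex of $G$. Then $T\subset\phi^{-1}(N_{g(T)})$, so $T\approx T'$
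implies $g(T)\approx g(T')$. Put $\pi(T)=\sigma(g(T))$. For the other $T$, let
$\pi(T)$ be any member of $\sU$ containing $T$.

\emph{Property} (1). If the $\rho$-ball about $T$ meets $G$, then $g(\cdot)$ is
defined on it and maps it into the $\rho$-ball $B$ about $g(T)$. So its union is
null-homotopic in $O_B$. Otherwise its union has diameter $\le\eta$, and hence
is null-homotopic in a single member of $\sU$, which meets $\pi(T)$.

\emph{Property} (2). Put $\sigma_\omega(V)=\sigma_\omega(x_V)$ and
$\sigma_\omega(U)=U$. Then $\sigma_\omega(z)\approx\sigma(z)$, and
$\sigma_\omega$ sends each outer edge to an edge or a vertex of $\sU$. Define
mod 2 chains in the graph $\sU$ by
\[
c_\omega(a)=(\sigma_\omega)_\#\chi(a),\qquad
\beta_\omega(z,a)=\partial c_\omega(a)+\sigma_\omega(z).
\]
Regard them as vectors with entries $0,1$. Let
$\Phi_0(z,a)\in L_1([0,1);l_1)$ be the function
$\omega\mapsto(c_\omega(a),D\beta_\omega(z,a))$.

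Pass from $(z,a)$ to $(z',a\lambda(z,z'))$. Along an outer edge, $\beta_\omega$
does not change and $c_\omega$ changes by at most one edge. Along an inner
edge, $c_\omega$ does not change, and $\beta_\omega$ changes in two entries for
a set of $\omega$ of measure $\le1/(2D)$. In both cases $\Phi_0$ moves by at
most $1$. On the other hand, take any $(z,a)$, $(z',a')$ and $\omega$. Either
the two chains $\beta_\omega$ differ, or $c_\omega(a)+c_\omega(a')$ contains a
path from $\sigma_\omega(z)$ to $\sigma_\omega(z')$. Hence
\[
\|\Phi_0(z,a)-\Phi_0(z',a')\|\ge d(\sigma z,\sigma z')-2 .
\]
We require $H\ge2\max\|\Phi_0\|+D$. Then
$\Phi_1(z,u)=\frac1N\bigoplus_i\Phi_0(z,u_i)$ is $2$-Lipschitz on $G$ and
satisfies the same lower bound.

For $T\in\sU'$ choose $y_T\in T$ and put $\theta(T)=\max(0,1-d(T,G)/H)$. Let
$\Phi(T)$ be the function of $s\in[0,1)$ equal to $(\Phi_1(g(T)),0)$ for
$s<\theta(T)$, and to $(0,Dp(y_T))$ otherwise. For adjacent tiny members we
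have $\|p(y_T)-p(y_{T'})\|\le1/D$. So adjacent members have images at distance
at most $2+(\max\|\Phi_0\|+D)/H\le3$. The lower bound in (2) holds for each $s$
separately. For two values of the first kind it was just proved. Values of
different kinds are at distance $\ge D$. Two values of the second kind have
disjoint supports unless $d(\pi T,\pi T')\le2$.

\emph{Property} (3). Give $A^N$ the uniform probability measure, and put
$\gamma=\exp(-N/(2H^2))$. By the bounded differences inequality \cite{Mc}, any
two subsets of measure $>\gamma$ contain points which differ in at most $N/H$
coordinates. Divide $S^{k+\ell}$ into at most $\kappa=\kappa(k,R,\delta)$ pieces
of diameter $\le\delta$. We take $N$ so large that $8\kappa\gamma\le\delta^2$ and
$N/H\ge2R+3$. One more condition on $N$ appears below.

Let $f$ be an $(\ell,\e)$-family on $\sU'$, and write $f_{z,u}$ for its members
on $G$. Call $u$ \emph{typical} for $(z,b)$ if the set of $u'$ for which
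$f_{z,u'}(b)$ lies in the same piece as $f_{z,u}(b)$ has measure $>\gamma$. The
other $u$ have total measure $\le\kappa\gamma$. Right multiplication preserves
the measure. So if $z\approx z'$, and $u,u'$ are typical for $(z,b),(z',b)$,
then $|f_{z,u}(b)-f_{z',u'}(b)|\le\e+2\delta$. Let $\bar f_z$ be the mean of
$f_{z,u}$ over $u$. For $z\approx z'$ and independent random $u,u'$ we get
\[
\langle\bar f_z,\bar f_{z'}\rangle
=1-\tfrac12\,\mathbf E|f_{z,u}-f_{z',u'}|^2\ge1-\tfrac12(\e+3\delta)^2 .
\]
Since $|\bar f_z|\le1$, the maps $\bar f_U/|\bar f_U|$, $U\in\sU$, form an
$(\ell,\e+3\delta)$-family. It remains to compare the degrees.

Let $(p_V)$ be a partition of unity subordinate to $\sV$. The map defined by
$f$ factors through $P\times\R^\ell$, and $\phi$ is homotopic to the inclusion.
As $V\subset W_{(V,1)}$, the degree of $f$ is that of the normalization of
\[
F_0(y,b)=\sum_Vp_V(y)f_{V,1}(b).
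\]
We shall deform the constant $1\in A^N$ to a typical element depending on $b$.

Take the standard triangulation of a cubical lattice in $\R^\ell$, so fine that
every $f_{z,u}$ varies by at most $\delta$ on each simplex. Order its vertices
$v$, and assign to them independent random elements $u^v\in A^N$. For
$b\in\R^\ell$ divide $[0,1)$ into consecutive half-open intervals whose lengths
are the barycentric coordinates of $b$. Put $u(b)_i=u^v_i$, where the interval
of $v$ contains $(i-1)/N$. On a simplex $\Delta$ this rule gives at most
$(N+1)^\ell$ random variables, each uniformly distributed.

Fix $b_\Delta\in\Delta$. Consider the event that one of these variables is not
typical for some $(V,b_\Delta)$. Its probability is at most
$(N+1)^R|\sV|\kappa\gamma$, which tends to $0$ as $N\to\infty$, independently
of $f$. Only finitely many of these events are nonempty. Each is independent of
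the events of all simplices disjoint from $\Delta$, and the number of simplices
meeting $\Delta$ is bounded in terms of $R$. So for large $N$ the Lov\'asz local
lemma \cite{AS} gives a choice of the $u^v$ for which none of them occurs. Fix
such a choice.

Subdivide the triangulation so that, on each new simplex, the ends of the
intervals move by less than $1/N$. Let $t_w$ be the new barycentric
coordinates. For vertices $w,w'$ of a new simplex, $u(w)$ and $u(w')$ differ in
at most $2\ell+2$ places. Let $u^{(j)}(w)$ be $u(w)$ with all coordinates after
the $j$-th replaced by $1$. Put
\[
F_j(y,b)=\sum_{V,w}p_V(y)\,t_w(b)\,f_{V,u^{(j)}(w)}(b),\qquad0\le j\le N .
\]
At a given point, the vertices of $G$ which contribute to $F_j$ or $F_{j+1}$ are
pairwise equal or adjacent. So the linear homotopy from $F_j$ to $F_{j+1}$
misses $0$. Each vector $f_{V,u(w)}(b)$ contributing to $F_N(y,b)$ is within
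$\e+5\delta$ of $\bar f_{\sigma(V)}(b)$, and $y\in\sigma(V)$. So it is within
$1/2$ of $\bar f_U(b)/|\bar f_U(b)|$ for every $U\ni y$. Hence the linear
homotopy from $F_N$ to $\sum p_U\bar f_U/|\bar f_U|$ also misses $0$. All these
homotopies are constant outside a compact set, so the degrees agree.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Put $\sU_0=\{M\}$. Given $\sU_0,\dots,\sU_t$, let
$D_t=1+\max_{s\le t}\diam\sU_s$. Apply Lemma 6 to $\sU_t$ with $R=t+1$ and
$\delta_t=2^{-t}/(100D_t)$. This gives $\sU_{t+1}$, the map
$\pi:\sU_{t+1}\to\sU_t$, and $\Phi_{t+1}$.

Use polar coordinates $\R^n\setminus0=M\times(0,\infty)$. Let $\sW$ consist of
the sets $U\times(t-1,t+1)$ with $U\in\sU_t$, $t\ge1$, and of the open unit
ball, which corresponds to $t=0$. Let $X$ be $\R^n$ with the metric of Lemma 2.
It is quasi-isometric to the intersection graph of $\sW$. For a vertex
$x=(U,t)$ of this graph and $a\le t$, put $x_a=\pi^{t-a}U\in\sU_a$. For $a<0$ we
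set $\sU_a=\{M\}$. Note that $x\approx x'$ implies $x_a\approx x_a'$ whenever
both are defined.

\emph{Uniform contractibility.} Consider the ball of radius $\rho$ about
$x=(U,t)$ with $t\ge2\rho+2$, and put $a=t-\rho$. The union of its members lies
in $O\times I$, where $I=(a-1,t+\rho+1)$ and $O$ is the union of the $\rho$-ball
about $x_a$ in $\sU_a$. By Lemma 6(1) it is null-homotopic in $O'\times I$,
where $O'$ is the union of the $(\rho+1)$-ball about $x_{a-1}$. Moving radially
to the level $a-1$, we see that the $d_\sW$-diameter of $O'\times I$ is bounded
in terms of $\rho$. The remaining balls of radius $\rho$ lie in a single
Euclidean ball.

\emph{The embedding.} Fix an integer $r\ge1$. The kernel $\exp(-\|v-v'\|/r)$ on
an $L_1$-space is positive definite. So there are maps $\xi^a$ from $\sU_a$ to
the unit sphere of a Hilbert space with
\[
\langle\xi^a(U),\xi^a(U')\rangle=\exp(-\|\Phi_a(U)-\Phi_a(U')\|/r).
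\]
For $a\le0$ take $\xi^a$ constant. For $x=(U,t)$ define the unit vector
\[
\xi_r(x)=r^{-1/2}\bigoplus_{t-r<a\le t}\xi^a(x_a).
\]
For adjacent $x,x'$ the inner product is at least $(1-1/r)e^{-3/r}$, so
$\|\xi_r(x)-\xi_r(x')\|^2\le8/r$. For arbitrary $x,x'$, and a level $a\ge1$
which occurs in both sums, Lemma 6(2) gives
\[
d(x,x')\le2r+d(x_{a-1},x'_{a-1})\le2r+2+\|\Phi_a(x_a)-\Phi_a(x'_a)\|.
\]
If a level $a\le0$ occurs in both sums, then $d(x,x')\le2r$. Therefore
\[
\langle\xi_r(x),\xi_r(x')\rangle\le\exp\big((2r+2-d(x,x'))/r\big).
\]
Fix a vertex $o$. The map
$x\mapsto\bigoplus_{j\ge0}(\xi_{2^j}(x)-\xi_{2^j}(o))$ is Lipschitz. For every
$J$, the first $J$ summands each contribute at least $1$ to the squared
distance once $d(x,x')$ is large enough. So this map is a coarse embedding.

\emph{Degree.} Fix $m\ge0$ and put $\ell=m+1$, so that $k+\ell=n+m$. Let
$F:X\times\R^m\to S^{n+m}$ be $\e$-Lipschitz and equal to the base point outside
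a compact set. Put $\hat F(y,s,b)=F(sy,b)$ for $y\in M$ and $s\ge0$. Extend
$\hat F$ to $s\le0$, independently of $y$, by a compactly supported
null-homotopy of $F(0,\cdot):\R^m\to S^{n+m}$. Then
$\hat F:M\times\R^\ell\to S^{k+\ell}$ has degree $\pm\deg F$.

Choose $T\ge\ell$ such that $\hat F$ is constant for $s\ge T$. For $U\in\sU_T$
and $0\le s\le T$ the set $sU$ lies in a member of $\sW$. So its diameter in
$X$ is at most a constant $c$ independent of $T$. Pick $y_U\in U$. For
$2c\e\le1/(100D_\ell)$, the maps $\hat F(y_U,\cdot)$ form an
$(\ell,2c\e)$-family on $\sU_T$ of degree $\pm\deg F$.

Apply Lemma 6(3) for $t=T-1,\dots,\ell$. We get an $(\ell,\e')$-family of the
same degree on $\sU_\ell$, where
\[
\e'\le2c\e+3\sum_{t\ge\ell}\delta_t\le\frac4{100D_\ell}.
\]
Any two maps of this family are within $4/100$ of each other. So the associated
map on $M\times\R^\ell$ is homotopic, with compact support, to one which does
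not depend on the point of $M$. Hence $\deg F=0$. The bound on $\e$ does not
depend on $F$, so $X\times\R^m$ is not hyperspherical.
\end{proof}

\end{document}
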